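\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\renewcommand\phi{\varphi}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
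\def\Mab{\mathrm{M}}
\def\En{\mathrm{E}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\G{\mathbb{G}}
\def\K{\mathbb{K}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\ep{\varepsilon}
\def\cala{\mathcal{A}}
\def\calb{\mathcal{B}}
\def\calj{\mathcal{J}}
\def\call{\mathcal{L}}
\def\caln{\mathcal{N}}
\def\calo{\mathcal{O}}
\def\calp{\mathcal{P}}
\def\calq{\mathcal{Q}}
\def\calw{\mathcal{W}}
\def\calx{\mathcal{X}}
\def\caly{\mathcal{Y}}
\def\fa{\mathfrak{a}}
\def\fr{\mathfrak{r}}
\def\fu{\mathfrak{u}}
\def\tc{(\calx,\call)}
\def\Xd{X^{\mathrm{div}}}

\title[Balanced filtrations and K-stability]{Balanced filtrations and K-stability of polarized varieties with non-reductive automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Codogni and Dervan ask whether a polarized variety with non-reductive automorphism group is destabilized by a filtration canonically attached to that group. Ito shows that neither the Loewy nor the Socle filtration has this property. We prove that a filtration lying between these two destabilizes every klt polarized variety with non-reductive automorphism group. This gives an algebraic Matsushima theorem for arbitrary polarizations. For K-semistable Fano varieties, the filtration is induced by a special test configuration. We also prove that every K-polystable klt polarized surface has reductive automorphism group.
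\end{abstract}

\maketitle

\section{Introduction}

If a polarized manifold $(X,L)$ has a constant scalar curvature K\"ahler (cscK) metric, then $\Aut(X,L)$ is reductive by Matsushima \cite{Ma} and Lichnerowicz \cite{Lic}. A non-trivial unipotent radical should therefore be an obstruction to K-polystability. Codogni and Dervan \cite{CD} propose to make this obstruction explicit on the section ring $R=\bigoplus_{k\geq0}R_k$, where $R_k=H^0(X,kL)$:

\begin{ques}\label{ques_main}
Let $(X,L)$ be a polarized variety such that $\Aut(X,L)$ is not reductive. Does the unipotent radical determine a canonical filtration of $R$ which destabilizes $(X,L)$?
\end{ques}

Their candidate is the Loewy filtration. Ito \cite{It} shows that it fails for a smooth toric Fano $3$-fold, and that its dual, the Socle filtration, fails for a singular one.

Reductivity has since been obtained in several cases by other methods. Alper, Blum, Halpern-Leistner and Xu \cite{ABHX} prove it for K-polystable Fano varieties with $L=-K_X$. For other polarizations, it is proved by classification for K-polystable smooth del Pezzo surfaces \cite{CM} and smooth Fano $3$-folds \cite{ACC}. For smooth $X$, uniform K-polystability is equivalent to the existence of a cscK metric \cite{CC,BJ3,DZ,Tr}, and so implies reductivity through analysis. This argument is not available for K-polystability itself \cite{Liu}. In the equivariant form of the equivalence \cite[Theorem A]{Tr}, reductivity is a part of the definition of stability. None of these proofs produces a filtration from the unipotent radical.

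The purpose of this paper is to answer Question \ref{ques_main} affirmatively. Let $\fu$ be the Lie algebra of the unipotent radical, and consider the filtrations of $R_k$ for which $\fu$ raises weights by at least one. The Loewy filtration is the smallest of them with non-negative weights. The Socle filtration, with its sign reversed, is the largest with non-positive weights. We take instead the one which minimizes the sum of the squares of the weights, and call it the \emph{balanced filtration}. For a single module, it is the weight filtration of Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP}; we borrow the name from Ib\'a\~nez N\'u\~nez \cite{IN}.

Let $\Mab$ be the non-Archimedean Mabuchi functional, i.e.\ the homogeneous version of the Donaldson-Futaki invariant $\DF$. See Section \ref{sec_K} for the other terms.

\begin{thm}\label{thm_main}
Let $(X,L)$ be a klt polarized variety such that $G=\Aut(X,L)$ is not reductive. Then the balanced filtration $\chi$ of $R$ is multiplicative, linearly bounded and $G$-invariant, has total weight zero on every $R_k$, and destabilizes $(X,L)$. More precisely:
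\begin{enumerate}
\item There exist $G$-equivariant test configurations $(\calx_j,\call_j)$ whose filtrations converge to $\chi$ and which satisfy $\limsup_j\Mab(\calx_j,\call_j)\leq0$.
\item If $\chi$ is equivalent to a product filtration $\chi_\xi$, then $\Fut(\xi)<0$.
\end{enumerate}
\end{thm}

The proof uses no K\"ahler metrics. It shows that uniform K-polystability implies reductivity, even if $X$ is singular and only equivariant test configurations are used:

\begin{cor}\label{cor_uniform}
Let $(X,L)$ be a klt polarized variety and $T$ a maximal torus of $G=\Aut(X,L)$. Assume that for some $\delta>0$,
\[
\DF\tc\geq\delta\inf_{\xi\in N(T)_\R}d_1(\chi_{\calx,\call},\chi_\xi)
\]
holds for every $G$-equivariant test configuration $\tc$. Then $G$ is reductive.
\end{cor}

We do not claim that $\chi$ is always finitely generated, and we do not decide whether ordinary K-polystability implies reductivity in every dimension. In the following two cases, we obtain a single destabilizing test configuration.

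\begin{thm}\label{thm_fano}
Let $X$ be a K-semistable $\Q$-Fano variety such that $\Aut(X)$ is not reductive. Up to scaling and translation, the balanced filtration of the anti-canonical ring is induced by an $\Aut(X)$-equivariant special test configuration with $\DF=0$ which is not of product type.
\end{thm}

\begin{thm}\label{thm_surface}
If a klt polarized surface $(X,L)$ is K-polystable, then $\Aut(X,L)$ is reductive.
\end{thm}

Theorem \ref{thm_fano} refines the reductivity theorem of \cite{ABHX}, which is not used in the proof. It also removes the reductivity assumption from Zhuang's theorem on equivariant K-polystability \cite{Zh}; see Corollary \ref{cor_equiv} and Example \ref{ex_V22}.

\vspace{2mm}
Section \ref{sec_K} collects what we need on filtrations and K-stability. In Section \ref{sec_bal}, we show that an invariant convex function is no larger at the balanced filtration than at the trivial one. In Section \ref{sec_adj}, we apply this principle to adjoint bundles. Theorem \ref{thm_main} is proved in Section \ref{sec_proof}, and Theorems \ref{thm_fano} and \ref{thm_surface} in Section \ref{sec_fg}. Section \ref{sec_ex} contains examples. All varieties are defined over $\C$.

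\section{Filtrations, test configurations, and K-stability}\label{sec_K}

From now on, $X$ is a klt projective variety of dimension $n$ and $L$ is an ample line bundle. The linear algebraic group $G=\Aut(X,L)$ includes the scalars and acts on $R$. We refer to \cite{BHJ,BJ1} for the facts recalled in this section.

\subsection{Filtrations}

We record a decreasing $\R$-filtration $\mathcal F^\bullet V$ of a finite dimensional vector space by the function $\chi(s)=\max\{a\mid s\in\mathcal F^aV\}$. Any two filtrations are split by a common basis. If $(e_i)$ splits $\chi$, the numbers $\chi(e_i)$ are the \emph{weights}, and we set
\[
\deg\chi=\sum\chi(e_i),\qquad\|\chi\|^2=\sum\chi(e_i)^2 .
\]

A \emph{filtration of $R$} consists of filtrations of $R_k$, for all sufficiently divisible $k$, which are \emph{multiplicative}, i.e.\ $\chi(ss')\geq\chi(s)+\chi(s')$, and \emph{linearly bounded}, i.e.\ $|\chi|\leq C_0k$ on $R_k\setminus0$ for some $C_0$. We set
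\[
\En(\chi)=\lim_k\frac{\deg(\chi|_{R_k})}{k\dim R_k},\qquad
d_1(\chi,\chi')=\lim_k\frac{\sum_i|\chi(e_i)-\chi'(e_i)|}{k\dim R_k},
\]
where $(e_i)$ is a common splitting basis of $R_k$. Convergence of filtrations refers to the pseudo-metric $d_1$. We say that $\chi$ and $\chi'$ are \emph{equivalent} if $d_1(\chi,\chi')=0$. If $\chi'\leq\chi$, then $d_1(\chi,\chi')=\En(\chi)-\En(\chi')$. The filtrations $\chi^{(d)}\leq\chi$ generated by $\chi|_{R_d}$ converge to $\chi$ as $d$ becomes divisible.

Let $\Xd$ be the set of valuations $b\ord_F$, where $F$ is a prime divisor over $X$ and $b\in\Q_{\geq0}$. We write $A(v)$ for the log discrepancy. Since $X$ is klt, the $\alpha$-invariant of $L$ is positive, so there is a constant $C_1$ with
\begin{equation}\label{eq_alpha}
0\leq v(s)\leq C_1kA(v)\qquad(s\in R_k\setminus0,\ v\in\Xd).
\end{equation}
A filtration $\chi$ of $R$ defines a bounded function on $\Xd$ by
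\[
\phi_\chi(v)=\sup\Big\{\frac{\chi(s)-v(s)}{k}\ \Big|\ k>0,\ s\in R_k\setminus0\Big\}.
\]

\begin{lem}\label{lem_cont}
Let $\chi,\chi'$ be filtrations of $R$ bounded by $C_0k$. If $d_1(\chi,\chi')<\eta^{n+1}$ for a rational number $0<\eta<1$, then
\[
\phi_\chi\geq\phi_{\chi'}-\eta(2C_0+1+C_1A).
\]
In particular, equivalent filtrations define the same function.
\end{lem}

\begin{proof}
Fix $s\in R_l\setminus0$. Let $k$ be large and divisible, and set $j=(1-\eta)k/l$. In a common splitting basis of $R_k$, the number of $e_i$ with $\chi(e_i)<\chi'(e_i)-\eta k$ is less than $\dim R_{\eta k}$. Hence there is $f\in R_{\eta k}\setminus0$ such that $s^jf$ involves none of these $e_i$. Then
\[
\chi(s^jf)\geq\chi'(s^jf)-\eta k\geq j\chi'(s)-(C_0+1)\eta k .
\]
By \eqref{eq_alpha}, we get $\phi_\chi(v)\geq(1-\eta)(\chi'(s)-v(s))/l-\eta(C_0+1+C_1A(v))$. It remains to take the supremum over $s$ and use $\phi_{\chi'}\leq C_0$.
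\end{proof}

\subsection{K-stability}

Our test configurations $\tc$ are normal and relatively ample, and are compactified over $\P^1$ when we take intersection numbers. Each has a finitely generated $\Z$-valued filtration $\chi_{\calx,\call}$. It is \emph{$G$-equivariant} if the action of $G$ on $(X,L)\times\G_m$ extends to $\tc$, or equivalently if $G$ preserves $\chi_{\calx,\call}$. With $\bar S=-n(K_X\cdot L^{n-1})/(L^n)$, we have
\[
\En(\chi_{\calx,\call})=\frac{(\call^{n+1})}{(n+1)(L^n)},\qquad
\Mab\tc=\frac{(K^{\log}_{\calx/\P^1}\cdot\call^n)}{(L^n)}+\bar S\,\En(\chi_{\calx,\call}),
\]
where $K^{\log}_{\calx/\P^1}=K_{\calx/\P^1}+\calx_{0,\mathrm{red}}-\calx_0$. Using $K_{\calx/\P^1}$ instead gives $\DF\tc$. A normalized base change $t\mapsto t^q$ multiplies $\Mab$ by $q$, and the filtration by $q$ up to equivalence. For divisible $q$, it makes $\calx_0$ reduced, and then $\Mab=\DF$. We say that $(X,L)$ is \emph{K-semistable} if $\DF\geq0$ for all test configurations, and \emph{K-polystable} if moreover equality holds only for those of product type.

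Let $T\subset G$ be a torus with cocharacter lattice $N(T)$, and let $\xi\in N(T)_\R$. On any $T$-module, $\chi_\xi$ denotes the filtration which gives the weight $\langle m,\xi\rangle$ to the eigenspace of a character $m$. On $R$, we call it a \emph{product filtration}. The Futaki invariant $\Fut(\xi)$ is linear in $\xi$. For rational $\xi$, it is the value of $\Mab$ at the test configuration with filtration $\lfloor\chi_\xi\rfloor$.

\begin{defn}\label{def_destab}
For a filtration $\chi$ of $R$, let $\Mab(\chi)$ be the infimum of $\liminf_j\Mab(\calx_j,\call_j)$ over all sequences of test configurations whose filtrations converge to $\chi$. We say that $\chi$ \emph{destabilizes} $(X,L)$ if $\Mab(\chi)<0$, or if $\Mab(\chi)=0$ and $\chi$ is not equivalent to a product filtration.
\end{defn}

\begin{rem}
The extension of $\Mab$ by Boucksom and Jonsson \cite{BJ2} is lower semicontinuous, so its value at $\chi$ is at most $\Mab(\chi)$. Hence our definition extends the one for test configurations, and a destabilizing filtration violates the $\widehat{\mathrm K}$-polystability of \cite{BJ3}. Since $\Mab(\chi_\xi)\leq\Fut(\xi)$ by rational approximation, (1) and (2) of Theorem \ref{thm_main} imply that $\chi$ destabilizes $(X,L)$.
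\end{rem}

\section{Balanced filtrations}\label{sec_bal}

In this section, $U$ is a unipotent group with Lie algebra $\fu$. All $U$-modules are finite dimensional. A filtration $\chi$ of a $U$-module $V$ is \emph{admissible} if
\[
\chi(Ns)\geq\chi(s)+1\qquad(N\in\fu,\ s\in V).
\]
The Loewy filtration $\chi^L(s)=\max\{i\mid s\in\fu^iV\}$ is admissible. So is $-\iota$, where $\iota(s)=\min\{i\mid\fu^{i+1}s=0\}$ describes the Socle filtration.

\subsection{Norms}

Let $\K=\C(t)$. A \emph{norm} on $V_\K=V\otimes\K$ is a function of the form
\[
\alpha\Big(\sum f_ie_i\Big)=\min_i(\ord_tf_i+a_i)
\]
for a $\K$-basis $(e_i)$ and weights $a_i\in\R$. It is \emph{rational} if the $a_i$ are rational. Two norms are diagonal in a common basis, with weights $a_i$ and $b_i$, and their distance is $(\sum(a_i-b_i)^2)^{1/2}$. The space $\caln(V)$ of norms is the extended Bruhat-Tits building of $\mathrm{GL}(V_\K)$. It is a complete $\mathrm{CAT}(0)$ space, and its geodesics interpolate the weights linearly in a common basis \cite{GI,BT,BH}.

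A filtration of $V$ defines a norm by taking a splitting basis for $(e_i)$. We write $o$ for the filtration with all weights zero, so that $d(o,\chi)=\|\chi\|$. The group $U(\K)$ and the \emph{rotations} $t\mapsto\zeta t$, $\zeta\in\C^\times$, act on $\caln(V)$ by isometries. Let $\Gamma$ be the group generated by the rotations and the elements $\exp(N/t)$ for $N\in\fu$.

\begin{lem}\label{lem_fixed}
The fixed points of $\Gamma$ in $\caln(V)$ are the admissible filtrations. There is a unique admissible filtration $\chi$ which minimizes $\|\chi\|$. It is rational and satisfies $-\iota\leq\chi\leq\chi^L$.
\end{lem}

\begin{proof}
If $\alpha$ is fixed by rotations, each lattice $\{\alpha\geq a\}$ is generated by elements $t^js$ with $s\in V$. So $\alpha$ is a filtration. It is admissible if and only if no $N/t$ decreases $\alpha$. This is equivalent to invariance under all $\exp(N/t)$, since $\exp$ and $\log$ are given here by polynomials over $\Q$.

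The fixed set is non-empty, closed and convex, so it has a unique point $\chi$ closest to $o$. The admissible filtrations split by a given basis form a polyhedron defined by inequalities $a_i-a_j\geq1$, and the point of such a polyhedron closest to the origin is rational.

Finally, take the minimum of the weights of $\chi$ and $\chi^L$ in a common splitting basis. This amounts to intersecting the subspaces $\mathcal F^aV$, so the result is admissible. Since $\chi^L\geq0$, its norm is at most $\|\chi\|$. Hence it equals $\chi$, and $\chi\leq\chi^L$. Taking sums of subspaces gives $\chi\geq-\iota$ in the same way.
\end{proof}

\begin{defn}
The filtration in Lemma \ref{lem_fixed} is the \emph{balanced filtration} of $V$. We denote it by $\chi_V$, or simply by $\chi$.
\end{defn}

By uniqueness, $\chi_V$ is preserved by every element of $\mathrm{GL}(V)$ which normalizes the image of $U$.

\subsection{Invariant convex functions}

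The following principle is the basis of this paper. Its proof uses the standard Moreau-Yosida regularization on $\mathrm{CAT}(0)$ spaces \cite{Ba}.

\begin{prop}\label{prop_principle}
Let $V_1,\dots,V_r$ be $U$-modules, and let $\Phi:\prod_i\caln(V_i)\to\R$ be a convex Lipschitz function which is invariant under the diagonal action of $\Gamma$. Then
\[
\Phi(\chi_{V_1},\dots,\chi_{V_r})\leq\Phi(o,\dots,o).
\]
\end{prop}

\begin{proof}
Write $\chi$ and $o$ for these two points of the product. Then $\chi$ is the $\Gamma$-fixed point closest to $o$. For $\lambda>0$, the function $\Psi=\Phi+\lambda\,d(\cdot,\chi)^2$ is strongly convex by the $\mathrm{CAT}(0)$ inequality. So it has a unique minimizer $\alpha_\lambda$, and
\[
\Psi(\beta)\geq\Psi(\alpha_\lambda)+\lambda\,d(\beta,\alpha_\lambda)^2\qquad\text{for all }\beta .
\]
Since $\Psi$ is $\Gamma$-invariant, $\alpha_\lambda$ is $\Gamma$-fixed, and hence $d(o,\alpha_\lambda)\geq d(o,\chi)$. Taking $\beta=o$, we obtain $\Phi(o)\geq\Phi(\alpha_\lambda)$. Taking $\beta=\chi$ and using that $\Phi$ is Lipschitz, we see that $\alpha_\lambda\to\chi$ as $\lambda\to\infty$.
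\end{proof}

\begin{cor}\label{cor_functorial}
\begin{enumerate}
\item $\deg\chi_V=0$ for every $U$-module $V$.
\item A $U$-equivariant linear map $f:V_1\otimes\dots\otimes V_p\to W_1\otimes\dots\otimes W_q$ preserves the tensor products of the balanced filtrations.
\end{enumerate}
\end{cor}

\begin{proof}
The function $\deg\alpha=\sum a_i-\ord_t\det(e_i)$ is affine and $\Gamma$-invariant. For (1), apply Proposition \ref{prop_principle} to $\pm\deg$. For (2), assume $f\neq0$ and set
\[
\Phi(\alpha_1,\dots,\alpha_p,\beta_1,\dots,\beta_q)=\sup_{s\neq0}\big\{({\textstyle\bigotimes}\alpha_i)(s)-({\textstyle\bigotimes}\beta_j)(fs)\big\}.
\]
In diagonalizing bases, $\Phi$ is a maximum of affine functions of the weights with bounded slopes, one for each non-zero matrix entry of $f$. So $\Phi$ is convex and Lipschitz. It is $\Gamma$-invariant and vanishes at $o$. Hence it is non-positive at the balanced filtrations.
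\end{proof}

\begin{ex}\label{ex_Ga}
Let $U=\G_a$ and $\fu=\C N$. By Corollary \ref{cor_functorial}(2), $\chi$ is compatible with direct sums. On a Jordan block $\langle s,Ns,\dots,N^ms\rangle$, it is given by $\chi(N^js)=j-m/2$. Thus $\chi=\frac12(\chi^L-\iota)$ on a Jordan basis. Up to indexing, $\chi$ is the monodromy weight filtration of $N$ \cite[1.6]{De}.
\end{ex}

\subsection{Section rings}\label{subsec_ring}

Let $U$ be a closed subgroup of the unipotent radical of $G$. Every line bundle $H$ on $X$ has a unique $U$-linearization, so $H^0(X,H)$ has a balanced filtration $\chi$. By Corollary \ref{cor_functorial}, $\chi(ss')\geq\chi(s)+\chi(s')$ for sections of any two line bundles.

If $H_1,H_2$ are ample, the ring $\bigoplus_{i,j\geq0}H^0(X,iH_1+jH_2)$ is finitely generated. By the Leibniz rule, its $(i,j)$-th piece is killed by $\fu^{C(i+j)+1}$ for some integer $C$. So Lemma \ref{lem_fixed} gives
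\begin{equation}\label{eq_bound}
|\chi|\leq C(i+j)\quad\text{on }H^0(X,iH_1+jH_2)\setminus0 .
\end{equation}
In particular, $\chi$ is a filtration of $R$ with $\deg(\chi|_{R_k})=0$ for all $k$, and $\En(\chi)=0$. If $U$ is the whole unipotent radical, $\chi$ is $G$-invariant. This proves the first assertions of Theorem \ref{thm_main}.

\section{Adjoint bundles}\label{sec_adj}

If $\chi$ is not finitely generated, the vanishing of the total weights does not directly bound $\Mab(\chi)$. We use the following inequality instead. We keep $U$ as in Subsection \ref{subsec_ring}.

\begin{thm}\label{thm_adj}
Let $H\sim_\Q aK_X+cL$ be an ample line bundle, where $a\geq1$ and $c>0$ are rational. Then for $\omega\in H^0(X,H)$,
\[
\chi(\omega)\geq\inf_{v\in\Xd}\big\{v(\omega)+aA(v)+c\,\phi_\chi(v)\big\},
\]
where $\phi_\chi$ is defined by the balanced filtration of $R$.
\end{thm}

\subsection{Adjoint norms}\label{subsec_adjnorm}

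Let $\calw$ be the set of valuations $w=\ord_F/\ord_F(t)$, where $F$ is a prime divisor over $X\times\A^1$ with $\ord_F(t)>0$. Let $A(w)\geq0$ be the log discrepancy with respect to $(X\times\A^1,X\times0)$. Restriction identifies the $\G_m$-invariant elements of $\calw$ with $\Xd$ and preserves $A$ \cite[Section 4]{BHJ}.

Let $B$ be an ample and base point free line bundle, and let $H\sim_\Q aK_X+cB$ be an ample line bundle with $a,c\in\Q_{>0}$. For $\alpha\in\caln(H^0(X,B))$ and $\omega\in H^0(X,H)_\K$, we set
\[
\phi_\alpha(w)=\max_{s\neq0}\{\alpha(s)-w(s)\},\qquad
\Adj_\alpha(\omega)=\inf_{w\in\calw}\{w(\omega)+aA(w)+c\,\phi_\alpha(w)\}.
\]
The maximum is attained on any diagonalizing basis of $\alpha$. We have $\phi_o=0$ and $\Adj_o=o$. We need four further properties.

\vspace{1mm}
(a) \emph{Naturality.} For divisible $q$, the number $w(\omega)-c\,w(s)+aA(w)$ is the normalized logarithmic order along $F$ of the rational pluricanonical form $(\omega^q/s^{qc})\wedge(dt/t)^{qa}$. It therefore does not depend on the model $X\times\A^1$ of $X_\K$. If an algebraic group acts on $X$, $B$ and $H$ compatibly with the relation $H\sim_\Q aK_X+cB$, it follows that $\Adj_{\alpha\circ g}=\Adj_\alpha\circ g$ for each of its $\K$-points $g$. The same holds for rotations.

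\vspace{1mm}
(b) \emph{Base change.} The definitions make sense over $\C(t^{1/q})$, with $w(t)=1$. By the logarithmic ramification formula, the new $\Adj_\alpha$ extends the old one. It is ultrametric and Galois invariant, so
\[
\Adj_\alpha\Big(\sum_{0\leq j<q}t^{j/q}\omega_j\Big)=\min_j\{j/q+\Adj_\alpha(\omega_j)\}.
\]
In particular, an inequality $\Adj_\alpha\leq\beta$ for a norm $\beta$ persists after the base change.

\vspace{1mm}
(c) \emph{Resolutions.} Let $\alpha$ be rational, with basis $(s_i)$ and weights $a_i$. Near $t=0$, take a log resolution $\pi:\caly\to X\times\A^1$ of $X\times0$ and of the fractional ideal generated by the $t^{-qa_i}s_i^q$, for divisible $q$. Then $\phi_\alpha(w)=w(D_\alpha)$ for a $\Q$-divisor $D_\alpha$ supported on $\caly_0$, and $\pi^*B+D_\alpha$ is semiample. Let $\Delta$ be the sum of $\caly_{0,\mathrm{red}}$ and the horizontal exceptional divisors, the latter with a rational coefficient slightly less than $1$. Then
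\[
\cala=K_\caly+\Delta-\pi^*(K_{X\times\A^1}+X\times0)
\]
is effective and exceptional. We have $A(w)\geq w(\cala)$, with equality for the components of $\caly_0$. Hence
\begin{equation}\label{eq_res}
\Adj_\alpha(\omega)\geq b\iff\dv(\pi^*\omega)+a\cala+cD_\alpha\geq b\,\caly_0\ \text{ near }\caly_0,
\end{equation}
and the infimum is attained at a component of $\caly_0$. If $\alpha$ is a filtration, we take $\pi$ to be $\G_m$-equivariant. For $\omega\in H^0(X,H)$, the infimum can then be taken over $\Xd$.

\vspace{1mm}
(d) \emph{Finite generation.} Let $\alpha$ be a rational filtration. Using $(ma,mc)$ for $mH$, we regard $\Adj_\alpha$ as a filtration of $\bigoplus_mH^0(X,mH)$. We have
\[
\pi^*H+a\cala+cD_\alpha\sim_\Q a(K_\caly+\Delta-\eta\caly_0+\Theta)
\]
over $\A^1$, where $\Theta\sim_\Q\frac ca(\pi^*B+D_\alpha)$ is general and $\eta>0$ is small. The pair on the right is klt. By \cite{BCHM}, the divisor on the left has an ample model over $\A^1$, given by a birational contraction $\caly\dashrightarrow\calx$. This model is a test configuration of $(X,H)$, and its filtration is $\lfloor\Adj_\alpha\rfloor$ by \eqref{eq_res}.

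\subsection{Convexity}

The next proposition is a non-Archimedean analogue of Berndtsson's positivity theorem \cite{Be}. As in \cite{ABHX}, we compare two norms on the surface $xy=t$.

\begin{prop}\label{prop_convex}
Let $a=1$. Then the function
\[
\Phi(\alpha,\beta)=\sup_{\omega\neq0}\{\Adj_\alpha(\omega)-\beta(\omega)\}
\]
on $\caln(H^0(X,B))\times\caln(H^0(X,H))$ is Lipschitz and convex, provided that $H^0(X,H)\neq0$.
\end{prop}

\begin{proof}
We have $\Phi(o,o)=0$, $|\phi_\alpha-\phi_{\alpha'}|\leq d(\alpha,\alpha')$ and $|\beta-\beta'|\leq d(\beta,\beta')$. So $\Phi$ is finite and Lipschitz, and it suffices to prove midpoint convexity for rational norms. Since we may add constants to the second variable, we are reduced to the following statement. Let $\alpha,\alpha',\beta,\beta'$ be rational, with midpoints $\bar\alpha,\bar\beta$. If $\Adj_\alpha\leq\beta$ and $\Adj_{\alpha'}\leq\beta'$, then $\Adj_{\bar\alpha}(\omega)\leq\bar\beta(\omega)$ for every $\omega\neq0$.

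Let $(s_i)$ diagonalize $\alpha,\alpha'$ with weights $a_i,a_i'$, and let $(e_j)$ diagonalize $\beta,\beta'$ with weights $b_j,b_j'$. Subtracting a large integer $m$ from $\alpha,\alpha'$ and $cm$ from $\beta,\beta'$, we may assume $a_i,a_i'\leq0$. By (b), we may replace $t$ by a root of $t$ and rescale, so that all these weights and $\Adj_{\bar\alpha}(\omega)$ are integers. Multiplying $\omega$ by a power of $t$, we may assume $\Adj_{\bar\alpha}(\omega)=0$.

Choose an affine neighborhood of $0\in\A^1$ on which, away from $0$, the section $\omega$ is regular and $(s_i),(e_j)$ are regular and form bases. Let $S\subset\A^2$ be its preimage under $t=xy$. Define an ideal $\fa$ on $X\times S$ by requiring that $\fa\otimes B$ be generated by the sections $x^{-a_i}y^{-a_i'}s_i$. It is trivial where $t\neq0$. Let $Z\subset X\times S$ be the divisor $\{x=y\}$, on which $t=x^2$.

On $Z$, the ideal is generated by the $t^{-(a_i+a_i')/2}s_i$. So by (b), the equality $\Adj_{\bar\alpha}(\omega)=0$ gives
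\[
w(\omega)+A_Z(w)\geq c\,w(\fa|_Z)+w(x)>c\,w(\fa|_Z)
\]
for every divisorial valuation $w$ over $Z$ centered in $\{x=0\}$. Hence $\omega$ is a section of $H\otimes\calj(Z,\fa|_Z^c)$, where $\calj$ denotes the multiplier ideal.

We extend $\omega$ to $X\times S$. Let $\rho:Y\to X\times S$ be a log resolution of $Z$ and $\fa$. Write $\fa\calo_Y=\calo_Y(-F)$, let $Z'$ be the strict transform of $Z$, and set
\[
D=K_Y+Z'+\lceil\rho^*(H-K_{X\times S}-Z)-cF\rceil .
\]
The divisor inside the round-up is $\Q$-linearly equivalent to $c(\rho^*B-F)$, which is nef and big over the affine surface $S$. By Kawamata-Viehweg vanishing, $H^1(Y,D-Z')=0$. Thus $H^0(Y,D)$ surjects onto
\[
H^0(Z',D|_{Z'})=H^0(Z,H\otimes\calj(Z,\fa|_Z^c)).
\]
Since $Z'\leq\rho^*Z$, we obtain a section $\tilde\omega$ of $H\otimes\calj(X\times S,\fa^c)$ which restricts to $\omega$. Write $\tilde\omega=\sum f_j(x,y)e_j$. The functions $f_j$ are regular on $S\setminus\{xy=0\}$.

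For general $y_0$, the restriction $\omega_0$ of $\tilde\omega$ to $\{y=y_0\}$ lies in the multiplier ideal of the restriction of $\fa^c$. There $t=y_0x$ is a coordinate, and the ideal is generated by the $t^{-a_i}s_i$. Hence
\[
w(\omega_0)+A(w)+1+c\,\phi_\alpha(w)>0\qquad(w\in\calw).
\]
By (c), we get $\beta(\omega_0)\geq\Adj_\alpha(\omega_0)>-1$. Since $\beta$ takes integer values, $\beta(\omega_0)\geq0$. This means that $\ord_xf_j\geq-b_j$ for all $j$. By symmetry, $\ord_yf_j\geq-b_j'$. So $x^{b_j}y^{b_j'}f_j$ is regular on $S$. Restricting to $x=y$, we find $\ord_t(f_j|_{x=y})+(b_j+b_j')/2\geq0$, that is, $\bar\beta(\omega)\geq0$.
\end{proof}

For the balanced filtration $\alpha$ of $H^0(X,B)$, we write $\phi_B$ and $\Adj_B$ in place of $\phi_\alpha$ and $\Adj_\alpha$. Multiplicativity gives $\phi_{B+B'}\geq\phi_B+\phi_{B'}$.

\begin{prop}\label{prop_adj}
If $a\geq1$, then $\Adj_B\leq\chi$ on $H^0(X,lH)$ for every $l\geq1$.
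\end{prop}

\begin{proof}
Assume first that $a=l=1$. The function $\Phi$ of Proposition \ref{prop_convex} is $\Gamma$-invariant by (a), and $\Phi(o,o)=0$. So the assertion follows from Proposition \ref{prop_principle}.

For the general case, we adapt an argument of Popa and Schnell \cite{PS}. Let $\psi$ be the function on $\Xd$ defined by the filtration $\Adj_B$ of $\bigoplus_lH^0(X,lH)$. By definition,
\begin{equation}\label{eq_psi}
\psi\leq aA+c\,\phi_B,\qquad\Adj_B(\omega)\leq v(\omega)+l\psi(v)\quad(\omega\in H^0(X,lH)).
\end{equation}
By (d), we can fix $m$ such that $mH$ is base point free and
\begin{equation}\label{eq_psi2}
m\psi(v)=\max\{\Adj_B(\omega)-v(\omega)\mid\omega\in H^0(X,mH)\setminus0\}.
\end{equation}
Set $\delta=\sup(\psi-\frac1m\phi_{mH})$, which is finite. For $l\geq1$ and divisible $q$, put $B'=q(l-\frac1a)H+\frac{qc}aB$. Then $lH\sim_\Q K_X+\frac1qB'$, and
\[
A+\tfrac1q\phi_{B'}\geq A+(l-\tfrac1a)(\psi-\delta)+\tfrac ca\phi_B\geq l\psi-(l-\tfrac1a)\delta
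\]
by \eqref{eq_psi}. Applying the first case to $lH$ and $B'$, and using \eqref{eq_psi} again, we get
\begin{equation}\label{eq_delta}
\chi\geq\Adj_B-(l-\tfrac1a)\delta\quad\text{on }H^0(X,lH).
\end{equation}
For $l=m$, this and \eqref{eq_psi2} give $\phi_{mH}\geq m\psi-(m-\frac1a)\delta$. Thus $m\delta\leq(m-\frac1a)\delta$, and so $\delta\leq0$. Now \eqref{eq_delta} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_adj}]
Apply Proposition \ref{prop_adj} with $B=dL$. By Lemma \ref{lem_cont}, we have $\frac1d\phi_{dL}=\phi_{\chi^{(d)}}\geq\phi_\chi-\eta_d(1+A)$ with $\eta_d\to0$. Hence
\[
\chi(\omega)\geq\inf_v\{v(\omega)+(a-c\eta_d)A(v)+c\,\phi_\chi(v)\}-c\eta_d .
\]
Since $v(\omega)\geq0$ and $\phi_\chi$ is bounded, the infimum can be restricted to $A(v)\leq C$, with $C$ independent of large $d$. So we can pass to the limit.
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

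\subsection{Approximation by test configurations}

We use the log canonical models of Subsection \ref{subsec_adjnorm}. They are close in spirit to the constructions of Li and Xu \cite{LX} and to the log discrepancy models of Darvas and Zhang \cite{DZ}.

\begin{proof}[Proof of Theorem \ref{thm_main}(1)]
For a small rational number $\ep>0$, the $\Q$-line bundle $L_\ep=L-\ep K_X$ is ample. By \eqref{eq_bound}, there is an integer $C_0$, independent of $\ep$, such that $|\chi|\leq C_0d$ on $H^0(X,dL_\ep)\setminus0$ for sufficiently divisible $d$. All $O(\cdot)$ below are uniform in $\ep$ and $d$.

Set $B=dL_\ep$ and let $\alpha$ be the balanced filtration of $H^0(X,B)$. We have $kL\sim_\Q k\ep K_X+\frac kdB$. With the notation of Subsection \ref{subsec_adjnorm}, put
\[
D=\tfrac1dD_\alpha,\qquad\calb=\pi^*L_\ep+D,\qquad\call'=\pi^*L+\ep\cala+D .
\]
Let $\tc$ be the ample model of $\call'$. It is a test configuration of $(X,L)$ with filtration $\lfloor\Adj_B\rfloor$. Since $\alpha$ is $G$-invariant, $\tc$ is $G$-equivariant. By Proposition \ref{prop_adj}, $\Adj_B\leq\chi$ on $R_k$ for $k\ep\geq1$. Hence
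\[
e:=\En(\chi_{\calx,\call})=-d_1(\chi_{\calx,\call},\chi)\leq0 .
\]
We will show that $e\geq-O(\ep)$ and $\Mab\tc\leq O(\ep)$ for a suitable $d$, which finishes the proof.

We compactify over $\P^1$. The number $e'=(\calb^{n+1})/((n+1)(L_\ep^n))$ is the value of $\En$ at the filtration generated by $\alpha$. It tends to $0$ as $d$ becomes divisible, because the balanced filtration of the section ring of $L_\ep$ has $\En=0$. We choose $d$ so that $|e'|\leq\ep^2$.

Let $\kappa=C_0+1$, and put $\calp=\call+\kappa\calx_0$ and $\calq=\calb+\kappa\caly_0$. We have $|\phi_B|\leq C_0d$ and $\Adj_B\geq-C_0k$ on $R_k$. So $\calp$ and $\calq$ are relatively semiample and their filtrations have positive weights. Hence they are nef. Their top self-intersections are
\[
p=(n+1)(L^n)(\kappa+e)>0,\qquad q=(n+1)(L_\ep^n)(\kappa+e').
\]
Since $(L_\ep^n)/(L^n)=1+\ep\bar S+O(\ep^2)$ and $e\leq0$, we have
\begin{equation}\label{eq_ratio}
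q/p\geq1+\ep\bar S-O(\ep^2).
\end{equation}

Fix an ample divisor $H_0$ on $X$ such that $K_X+H_0$ is ample. As $\cala$ is effective, Siu's inequality \cite[Theorem 2.2.15]{La} gives
\[
p=\vol(\calq+\ep\pi^*K_X+\ep\cala)\geq\vol(\calq-\ep\pi^*H_0)\geq q-(n+1)\ep\,(\calq^n\cdot\pi^*H_0).
\]
The last intersection number is bounded, since $\calq\leq\pi^*L_\ep+2\kappa\caly_0$ and both sides are nef. Thus $p\geq q-O(\ep)$, and $e\geq-O(\ep)$.

Next, we have $\call'-\calb=\ep(K_{\caly/\P^1}+\Delta-\caly_0)$. The map $\caly\dashrightarrow\calx$ is a birational contraction which contracts the horizontal part of $\Delta$. So this divisor pushes forward to $\ep K^{\log}_{\calx/\P^1}$. Computing on a common resolution, we get
\[
\ep(K^{\log}_{\calx/\P^1}\cdot\call^n)=((\calp-\calq)\cdot\call^n)=p-(\calq\cdot\calp^n)+\ep\kappa\bar S(L^n).
\]
By the Khovanskii-Teissier inequality \cite[Theorem 1.6.1]{La} and \eqref{eq_ratio},
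\[
\ep(L^n)\Mab\tc=p-(\calq\cdot\calp^n)+\frac{\ep\bar S}{n+1}\,p
\leq p\Big(1+\frac{\ep\bar S}{n+1}-\Big(\frac qp\Big)^{\frac1{n+1}}\Big)\leq O(\ep^2).\qedhere
\]
\end{proof}

\subsection{Product filtrations}

Theorem \ref{thm_main}(2) is a special case of the following proposition.

\begin{prop}\label{prop_product}
Let $U$ be a non-trivial closed subgroup of the unipotent radical of $G$, and let $\chi$ be its balanced filtration. If $\chi$ is equivalent on $R$ to a product filtration $\chi_\xi$, then $\Fut(\xi)<0$.
\end{prop}

\begin{proof}
Assume that $\Fut(\xi)\geq0$, where $\xi\in N(T)_\R$. Consider the ample line bundles $H=aK_X+cL$, where $a,c$ are positive integers and $aK_X$ is Cartier. They are naturally $G$-linearized.

\vspace{1mm}
\emph{Step 1: $\chi\geq\chi_\xi$ on $H^0(X,H)$.} Let $dL$ be base point free, and let $\alpha=\chi_\xi|_{R_d}$. If $\xi$ is integral, then $\chi_\xi=o\circ g$ for the element $g=\xi(t)\in T(\K)$. So $\Adj_\alpha=\chi_\xi$ by (a), and in particular
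\[
v(\omega)+aA(v)+\tfrac cd\phi_\alpha(v)\geq\chi_\xi(\omega)\qquad(v\in\Xd,\ \omega\in H^0(X,H)).
\]
This inequality extends to rational $\xi$ by rescaling $v$, and to real $\xi$ by continuity. By Lemma \ref{lem_cont}, we have $\phi_\chi=\phi_{\chi_\xi}\geq\frac1d\phi_\alpha$. So the claim follows from Theorem \ref{thm_adj}.

\vspace{1mm}
\emph{Step 2: $\chi=\chi_\xi$ on $H^0(X,H)$.} Suppose that $\chi(\omega)=\chi_\xi(\omega)+\gamma$ with $\omega\neq0$ and $\gamma>0$. Note that $\chi_\xi$ is additive on products of sections. By Step 1, we have $\chi\geq\chi_\xi$ on $H^0(X,2H+kL)$, and $\chi\geq\chi_\xi+\gamma$ on its subspace $\omega\cdot H^0(X,H+kL)$. Adding the degrees on this subspace and on the quotient, we obtain
\begin{equation}\label{eq_degree}
0=\deg\chi\geq\deg\chi_\xi+\gamma\,h^0(X,H+kL),
\end{equation}
where both degrees are taken on $H^0(X,2H+kL)$.

For integral $\xi$, asymptotic Riemann-Roch on the product test configuration \cite[Appendix A]{BHJ} gives the degree of $\chi_\xi$ on $H^0(X,2aK_X+mL)$ as
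\[
\frac{(L^n)}{n!}\Big(\En(\chi_\xi)\,m^{n+1}+(2a-\tfrac12)\big(\Fut(\xi)-\bar S\,\En(\chi_\xi)\big)m^n\Big)+O(m^{n-1}).
\]
By linearity, this holds for all $\xi$. In our case $\En(\chi_\xi)=\En(\chi)=0$. Letting $k\to\infty$ in \eqref{eq_degree}, we get $0\geq(2a-\frac12)\Fut(\xi)+\gamma$, a contradiction.

\vspace{1mm}
\emph{Step 3.} Choose $H$ very ample such that $X$ is projectively normal and its ideal is generated by quadrics. Put $V=H^0(X,H)$ and $V_2=H^0(X,2H)$, and let $\mu:V\otimes V\to V_2$ be the multiplication.

Let $I$ be a subspace of $\End V$ or of $\Hom(V\otimes V,V_2)$ which is stable under $U$ and $T$. We claim that
\begin{equation}\label{eq_trace}
\tr(\xi|I)\geq0 .
\end{equation}
Indeed, a generator of $\det I\subset I^{\otimes\dim I}$ is a non-zero $U$-equivariant map between tensor products of copies of $V$ and $V_2$, and it has $\xi$-weight $\tr(\xi|I)$. By Corollary \ref{cor_functorial}(2) and Step 2, it preserves $\chi_\xi$. So its weight is non-negative.

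Consider the $G$-equivariant map
\[
\partial:\End V\oplus\End V_2\to\Hom(V\otimes V,V_2),\qquad
\partial(f,f_2)=f_2\circ\mu-\mu\circ(f\otimes1+1\otimes f).
\]
Its kernel is the Lie algebra of $\Aut(X,H)$. The trace of $\xi$ on the source is zero, so \eqref{eq_trace} applied to the image gives $\tr(\xi|\ker\partial)\leq0$. A connected linear algebraic group acting on a normal variety fixes the class of every line bundle. Hence $\Aut(X,H)$ and $G$ have the same Lie algebra modulo scalars. Let $\fr\subset\End V$ be the Lie algebra of the unipotent radical of $G$. Since $\xi$ has trace zero on the reductive quotient, we obtain $\tr(\xi|\fr)\leq0$.

On the other hand, $\chi_\xi=\chi$ is admissible on $V$, and $0\neq\fu\subset\fr$. So $\xi$ has a positive weight on $\fr$. As $\fr$ is nilpotent, $\xi$ also has a positive weight on $\fr/[\fr,\fr]$. Hence there is a $T$-stable hyperplane $I\subset\fr$ containing $[\fr,\fr]$ with $\tr(\xi|I)<0$. It is an ideal of $\fr$, so it is stable under $U$. This contradicts \eqref{eq_trace}.
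\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_uniform}]
By base change, the assumed inequality also holds with $\Mab$ in place of $\DF$. Suppose that $G$ is not reductive. Then Theorem \ref{thm_main}(1) gives $\inf_\xi d_1(\chi,\chi_\xi)=0$. The infimum is attained, since $d_1(\chi_\xi,\chi_{\xi'})$ is a norm of $\xi-\xi'$. So $\chi$ is equivalent to some $\chi_\xi$, and $\Fut(\xi)<0$.

For $g\in G$, the filtrations $\chi_\xi$ and $\chi_\xi\circ g$ are equivalent, and both are additive on products. If they differed at a section $s$, they would differ by at least $k$ on all of $s^{Ck}R_k\setminus0$ for a large fixed $C$, contradicting the equivalence. So $\chi_\xi$ is $G$-invariant. The elements $\xi'$ for which $\chi_{\xi'}$ is $G$-invariant form a rational polyhedral cone. This cone therefore contains an integral point with $\Fut(\xi')<0$. It gives a $G$-equivariant test configuration with $\DF<0$, a contradiction.
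\end{proof}

\section{Finite generation}\label{sec_fg}

\subsection{K-semistable Fano varieties}

Let $X$ be a K-semistable $\Q$-Fano variety and $L=-rK_X$. Let $S(v)$ be the expected vanishing order of $-K_X$ along $v$. We use the following results.
\begin{itemize}
\item $S(v)\leq A(v)$ for every quasi-monomial valuation $v$ \cite{Fu,Li,BlJ}.
\item On a klt variety, a finite log canonical threshold of a graded sequence of ideals is computed by a quasi-monomial valuation \cite[Theorem 1.1]{Xu}.
\item A prime divisor $F$ over $X$ with $S(F)=A(F)$ induces a special test configuration with $\DF=0$ \cite[Theorem 4.1]{BX}.
\end{itemize}
The passage from a filtration to a valuation in the next proof follows Xu and Zhuang \cite{XZ}.

\begin{proof}[Proof of Theorem \ref{thm_fano}]
Put $\theta=A+\frac1r\phi_\chi$. Since $\chi\leq v+k\phi_\chi(v)$ on $R_k$, we have $0=\En(\chi)\leq rS(v)+\phi_\chi(v)$. Thus $\theta\geq0$. For every $a\geq1$, we have $kL\sim_\Q aK_X+(k+\frac ar)L$. So Theorem \ref{thm_adj} gives
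\[
\chi(s)\geq\inf_v\{v(s)+k\phi_\chi(v)+a\theta(v)\}\qquad(s\in R_k).
\]
Letting $a\to\infty$, we see that $\inf\theta=0$. We also obtain
\begin{equation}\label{eq_max}
\chi(s)=\inf_{v\in\Xd}\{v(s)+k\phi_\chi(v)\}.
\end{equation}

Since $U$ acts non-trivially and the total weights vanish, some section $s_0\neq0$ has $\chi(s_0)>0$. By \eqref{eq_alpha}, $\phi_\chi\geq c_0-C_1A$ for some $c_0>0$. So if $\theta(v_j)\to0$, then $\liminf A(v_j)>0$.

Let $\fa_k^x$ be the base ideal of $\{s\in R_k\mid\chi(s)\geq kx\}$. Then $v(\fa^0_\bullet)\geq-\phi_\chi(v)=r(A(v)-\theta(v))$. Applying this to the $v_j$, we get $\lct(\fa^0_\bullet)\leq1/r$. Hence there is a quasi-monomial valuation $w$ with $w(\fa_\bullet^0)\geq rA(w)>0$.

The function $x\mapsto w(\fa_\bullet^x)$ on $\Q$ is convex, finite near $0$, and zero for $x\ll0$. So it has a supporting line of positive slope at $0$. Rescaling $w$, we may assume that the slope is $1$. Then $w(\fa_\bullet^x)\geq x+rA(w)$ for all $x\in\Q$, and therefore
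\[
\chi(s)\leq\chi_w(s):=w(s)-krA(w)\qquad(s\in R_k).
\]
Since $\En(\chi_w)=r(S(w)-A(w))\leq0=\En(\chi)$, the two filtrations are equivalent. Hence $\phi_\chi=\phi_{\chi_w}$, and \eqref{eq_max} gives $\chi\geq\chi_w$. Thus $\chi=\chi_w$ and $S(w)=A(w)$.

Now $w(s/s')=\chi(s)-\chi(s')$ is rational for non-zero $s,s'\in R_k$. A quasi-monomial valuation with rational values is a multiple of some $\ord_F$. So $F$ induces a special test configuration with $\DF=0$, whose filtration is $\chi$ up to scaling and translation. It is $\Aut(X)$-equivariant because $\chi$ is invariant. It is not of product type by Proposition \ref{prop_product}.
\end{proof}

\begin{cor}\label{cor_equiv}
Let an algebraic group $G'$, not necessarily reductive, act on a $\Q$-Fano variety $X$. If $X$ is K-polystable with respect to $G'$-equivariant test configurations, then $X$ is K-polystable.
\end{cor}

\begin{proof}
An $\Aut(X)$-equivariant test configuration is $G'$-equivariant, so we may assume $G'=\Aut(X)$. By \cite[Theorem 1.1]{Zh}, $X$ is K-semistable, and it is K-polystable if $G'$ is reductive. Theorem \ref{thm_fano} shows that $G'$ is reductive.
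\end{proof}

\subsection{Socle filtrations and surfaces}

The Socle filtration need not destabilize $(X,L)$, but for a one-dimensional group its finite generation is enough.

\begin{prop}\label{prop_socle}
Let $U\simeq\G_a$ be a subgroup of the unipotent radical of $G$. If the Socle filtration of $R$ with respect to $U$ is finitely generated, then so is the balanced filtration, and $(X,L)$ is not K-polystable.
\end{prop}

\begin{proof}
Let $\fu=\C N$. Let $f_it^{m_i}$ be finitely many homogeneous generators of the algebra $\bigoplus_{m\geq0}(\ker N^{m+1})t^m$. Let $\chi'$ be the smallest multiplicative filtration with $\chi'(N^jf_i)\geq j-m_i/2$ for all $i,j$. By Example \ref{ex_Ga}, $\chi'\leq\chi$. By the Leibniz rule, $\chi'$ is admissible.

If $N^{m+1}s=0$, then $st^m$ is a polynomial in the generators, so $\chi'(s)\geq-m/2$. Hence $\chi'(N^js)\geq j-m/2$. Applying this to a Jordan basis, we get $\chi'=\chi$.

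Thus $2\chi$ is a finitely generated $\Z$-valued filtration whose total weights vanish. It defines a possibly non-normal test configuration with $\DF=0$. The normalization has $\DF\leq0$, and its filtration is equivalent to $2\chi$ \cite{BHJ}. If it is of product type, then $\DF<0$ by Proposition \ref{prop_product}. In either case, $(X,L)$ is not K-polystable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_surface}]
Assume that $G$ is not reductive, and take $U$ and $N$ as in Proposition \ref{prop_socle}. We show that the Socle filtration is finitely generated.

Take a $U$-equivariant resolution $\pi:Y\to X$ on which the rational quotient by $U$ is a morphism $f:Y\to C$ to a smooth curve. A general fiber $F\simeq\P^1$ is the closure of an orbit and has one fixed point. These points sweep out a section $\Sigma$. Put $e=(\pi^*L\cdot F)>0$. The module $H^0(F,k\pi^*L)$ consists of the polynomials of degree at most $ke$ in one variable, with $N$ acting by differentiation. So for $s\in R_k$,
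\[
N^{m+1}s=0\iff\ord_\Sigma(s)\geq ke-m .
\]
It therefore suffices to show that $\bigoplus_{0\leq j\leq ke}H^0(Y,k\pi^*L-j\Sigma)$ is finitely generated.

Since $U$ is unipotent, every function in $\C(C)$ is a ratio of invariant sections. Hence $\pi^*L-e\Sigma$ has Iitaka dimension one, and it has degree zero on $F$. For $0\leq x\leq e$, let
\[
\pi^*L-x\Sigma=P_x+Z_x
\]
be the Zariski decomposition. Then $P_0=\pi^*L$ is semiample, $P_e$ is the pullback of an ample $\Q$-divisor on $C$, and $Z_e$ is vertical. By convexity of the negative part and $Z_0=0$, we have $Z_x\leq\frac x{x'}Z_{x'}$ for $0<x\leq x'\leq e$. So the support of $Z_x$ is vertical and increases with $x$. It follows that $P_x$ is piecewise affine in $x$, with finitely many break points, all rational.

Let $0<x<e$ be rational. Then $P_x$ is the sum of $(1-\frac xe)P_0+\frac xeP_e$ and an effective vertical divisor. So $P_x$ is big and has positive degree on every horizontal curve. The curves of degree zero are thus vertical and form a negative definite configuration. Since $R^1f_*\calo_Y=0$, every effective divisor $Z$ supported on them has $H^1(\calo_Z)=0$. By Artin's criterion \cite{Ar}, they are contracted to rational singularities of a projective surface. The divisor $P_x$ descends to this surface, where it is ample by the Nakai-Moishezon criterion. Hence $P_x$ is semiample.

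Over each interval $[x,x']$ on which the positive part is affine, our algebra has the same Veronese subalgebra as the section ring of the two semiample divisors $P_x$ and $P_{x'}$. So it is finitely generated, and Proposition \ref{prop_socle} applies.
\end{proof}

\section{Examples}\label{sec_ex}

\begin{ex}
The toric Fano varieties in \cite[Section 4]{It} have unipotent radical $\G_a$, and their polytopes have the form $\{(u',z)\mid u'\in F',\ -1\leq z\leq h(u')\}$. Ito shows that the Loewy and Socle filtrations are given by the functions $h(u')-z$ and $z+1$. By Example \ref{ex_Ga}, the balanced filtration is given by
\[
\tfrac12(h(u')-1)-z .
\]
In his three examples, $h$ is piecewise linear with integer coefficients and is not affine. So $2\chi$ defines a test configuration with $\DF=0$ which is not of product type. The vanishing of the total weight of $\chi$ also explains why the invariants computed in \cite{It} for the Loewy and Socle filtrations are opposite to each other: they are $\pm\frac29$, $\pm\frac{21}{160}$ and $\mp\frac9{128}$.
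\end{ex}

\begin{ex}\label{ex_V22}
Let $X^a$ be the prime Fano $3$-fold of degree $22$ with $\Aut^0(X^a)=\G_a$. It is K-semistable and degenerates to the Mukai-Umemura $3$-fold $X_0$ \cite[Example 1.4]{CS}. By Theorem \ref{thm_fano}, it has an equivariant destabilizing test configuration. In \cite[Example 4.12]{Zh}, however, $X^a$ is stated to be equivariantly K-polystable, so we describe the action explicitly.

In the $\mathrm{SL}_2$-equivariant deformation space of $X_0$, the variety $X^a$ corresponds to a vector fixed by the upper unitriangular matrices $u(b)$. Put $\lambda(t)=\mathrm{diag}(t,t^{-1})$. The varieties $X_t=\lambda(t)X^a$ tend to $X_0$ and form a test configuration. The element $u(b)$ acts on $X_t$ by
\[
\lambda(t)u(b)\lambda(t)^{-1}=u(t^2b).
\]
This action extends over $t=0$ and commutes with $\G_m$, and it is trivial on $X_0$. The definition of an equivariant test configuration, here as in \cite[Definition 2.1]{Zh}, allows this. So the assertion of \cite[Example 4.12]{Zh} needs a more restrictive definition, in which the action on the central fiber is faithful.
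\end{ex}

\begin{thebibliography}{BCHM}
\bibitem[ABHX]{ABHX} J.~Alper, H.~Blum, D.~Halpern-Leistner and C.~Xu, \emph{Reductivity of the automorphism group of K-polystable Fano varieties}, Invent. Math. 222 (2020).
\bibitem[ACC]{ACC} H.~Abban, P.~Cascini and I.~Cheltsov, \emph{A Matsushima theorem for K-polystable polarised smooth Fano threefolds}, arXiv:2604.20440.
\bibitem[Ar]{Ar} M.~Artin, \emph{Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. 84 (1962).
\bibitem[Ba]{Ba} M.~Ba\v c\'ak, \emph{Convex analysis and optimization in Hadamard spaces}, De Gruyter, 2014.
\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Be]{Be} B.~Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).
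\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[BHJ]{BHJ} S.~Boucksom, T.~Hisamoto and M.~Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).
\bibitem[BJ1]{BJ1} S.~Boucksom and M.~Jonsson, \emph{A non-Archimedean approach to K-stability, I: Metric geometry of spaces of test configurations and valuations}, Ann. Inst. Fourier 75 (2025).
\bibitem[BJ2]{BJ2} S.~Boucksom and M.~Jonsson, \emph{A non-Archimedean approach to K-stability, II: Divisorial stability and openness}, J. Reine Angew. Math. 805 (2023).
\bibitem[BJ3]{BJ3} S.~Boucksom and M.~Jonsson, \emph{On the Yau-Tian-Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.
\bibitem[BlJ]{BlJ} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).
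\bibitem[BT]{BT} F.~Bruhat and J.~Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local}, Bull. Soc. Math. France 112 (1984).
\bibitem[BX]{BX} H.~Blum and C.~Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).
\bibitem[CC]{CC} X.~Chen and J.~Cheng, \emph{On the constant scalar curvature K\"ahler metrics, I, II}, J. Amer. Math. Soc. 34 (2021).
\bibitem[CD]{CD} G.~Codogni and R.~Dervan, \emph{Non-reductive automorphism groups, the Loewy filtration and K-stability}, Ann. Inst. Fourier 66 (2016); corrigendum, 68 (2018).
\bibitem[CM]{CM} I.~Cheltsov and J.~Martinez-Garcia, \emph{Unstable polarized del Pezzo surfaces}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem[CS]{CS} I.~Cheltsov and C.~Shramov, \emph{K\"ahler-Einstein Fano threefolds of degree 22}, arXiv:1803.02774.
\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980).
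\bibitem[DZ]{DZ} T.~Darvas and K.~Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint, 2025.
\bibitem[Fu]{Fu} K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem[GI]{GI} O.~Goldman and N.~Iwahori, \emph{The space of $p$-adic norms}, Acta Math. 109 (1963).
\bibitem[HKKP]{HKKP} F.~Haiden, L.~Katzarkov, M.~Kontsevich and P.~Pandit, \emph{Semistability, modular lattices, and iterated logarithms}, J. Differential Geom. 123 (2023).
\bibitem[IN]{IN} A.~Ib\'a\~nez N\'u\~nez, \emph{Refined Harder-Narasimhan filtrations in moduli theory}, preprint, 2023.
\bibitem[It]{It} A.~Ito, \emph{Examples on Loewy filtrations and K-stability of Fano varieties with non-reductive automorphism groups}, arXiv:1903.00652.
\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry, I, II}, Springer, 2004.
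\bibitem[Li]{Li} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).
\bibitem[Lic]{Lic} A.~Lichnerowicz, \emph{Sur les transformations analytiques des vari\'et\'es k\"ahl\'eriennes compactes}, C. R. Acad. Sci. Paris 244 (1957).
\bibitem[Liu]{Liu} J.~Liu, \emph{Disproof of the Yau-Tian-Donaldson conjecture}, preprint, 2026.
\bibitem[LX]{LX} C.~Li and C.~Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. 180 (2014).
\bibitem[Ma]{Ma} Y.~Matsushima, \emph{Sur la structure du groupe d'hom\'eomorphismes analytiques d'une certaine vari\'et\'e k\"ahl\'erienne}, Nagoya Math. J. 11 (1957).
\bibitem[PS]{PS} M.~Popa and C.~Schnell, \emph{On direct images of pluricanonical bundles}, Algebra Number Theory 8 (2014).
\bibitem[Tr]{Tr} A.~Trusiani, \emph{A solution to the Yau-Tian-Donaldson conjecture through special Fujita approximations}, with an appendix by S.~Boucksom, arXiv:2605.30063.
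\bibitem[Xu]{Xu} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).
\bibitem[XZ]{XZ} C.~Xu and Z.~Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. 192 (2020).
\bibitem[Zh]{Zh} Z.~Zhuang, \emph{Optimal destabilizing centers and equivariant K-stability}, Invent. Math. 226 (2021).
\end{thebibliography}

\end{document}
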